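# Short-time behaviour of the spectrum on pinned path spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ornstein–Uhlenbeck operator of the Brownian bridge of lifetime $T$ on a compact Riemannian manifold. Formally it is the Witten Laplacian of the energy functional, and its low-lying spectrum is expected to be governed by the geodesics as $T\to0$. We prove this on the whole pinned path space when the Ricci curvature is positive. For non-conjugate endpoints, each low-lying eigenvalue converges to the value predicted by the harmonic oscillators attached to the geodesics. In the simply connected case, the exponentially small eigenvalues obey an Eyring–Kramers law. The main ingredient is an extension of the Riccati estimates for entropic interpolations to arbitrary tilts of the bridge.

## 1. Introduction

In his paper on Morse theory [Wit82], E. Witten explained how the critical points of a function $E$ appear, as $T\to0$, in the spectrum of the Laplacian of the measure $e^{-E/T}d\mathrm{vol}$. The original setting of Morse theory is infinite dimensional. There $E$ is the energy of paths between two points $x,y$ of a manifold $M$, and its critical points are the geodesics. The measure is then the law of the Brownian bridge of lifetime $T$, and its Laplacian is the Ornstein–Uhlenbeck operator $\mathcal L_T$. The problem of establishing Witten's picture for $\mathcal L_T$ has been pursued since the work of Eberle [Ebe03a, Ebe03b] and Aida [Aid03].

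The known asymptotic results are local, or concern a single geodesic. Eberle studied Dirichlet eigenvalues on subsets of the path space, and discretized loop spaces. Aida [Aid15] found the limit of the spectral gap near a minimizing geodesic, and on a class of manifolds with a pole. He recently treated low-lying Dirichlet eigenvalues on domains in pinned path groups [Aid25]. A compact manifold carries arbitrarily long geodesics, and these can destroy the spectral gap even when $M$ is simply connected [Ebe02]. To our knowledge, the limit of the first non-zero eigenvalue of the full operator had not been determined on any compact simply connected manifold.

We solve the problem for positive Ricci curvature. Let $0=\lambda_0(T)\le\lambda_1(T)\le\cdots$ be the min–max values of $\mathcal L_T$, normalized so that the flat spectrum is $\mathbb N$. Our results are as follows. Precise statements are in Section 4.5.

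- Theorem 4.8 gives the limit of every $\lambda_k(T)$ when $x$ and $y$ are not conjugate. The limits are the lowest of the numbers
$$\sum_i\big(\zeta_i(\gamma)^-+n_i|\zeta_i(\gamma)|\big),\qquad n_i\in\mathbb N,$$
where $\gamma$ runs over all geodesics from $x$ to $y$, stable or not, and the $\zeta_i(\gamma)$ are the eigenvalues of the Hessian $S_\gamma$ of $E$. On the unit sphere, $\lambda_1(T)\to1-d(x,y)^2/\pi^2$ when $0<d(x,y)<\pi$.

- Theorem 4.9 gives an equivalent of each exponentially small eigenvalue, with no genericity assumption on the critical values. For instance, if there are two local minimizers with $E(\gamma_0)<E(\gamma_1)$, separated by a single lowest mountain pass $\gamma$, then
$$\lambda_1(T)\sim\frac{|\zeta_1(\gamma)|}{2\pi}\sqrt{\frac{\det S_{\gamma_1}}{|\det S_\gamma|}}\;e^{-(E(\gamma)-E(\gamma_1))/T}.$$
Such formulas are known in finite dimension [BGK05, HKN04, Mic19] and on linear spaces of fields [BDG21].

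- Both results follow from Theorem 4.7, which holds for all $x,y$. It says that the spectrum of $\mathcal L_T$ below $1$ agrees with that of a Witten Laplacian on broken geodesics, up to a factor close to $1$ and an exponentially small error.

The long geodesics are controlled by an idea of Clerc, Conforti and Gentil [CCG20]. They bound an entropic interpolation independently of its final condition. Newton's equation makes the norm of its drift monotone, and the dimension yields a Riccati inequality whose solutions must not blow up before time $T$. We regard an arbitrary tilt $G\mu$ of the bridge $\mu$ as an entropic interpolation with a force term, the gradient of $\log G$. The argument survives, at a price given by the Fisher information of $G$.

**Organization.** Section 2 fixes the setting. Section 3 treats the model of broken geodesics. Section 4 proves the Riccati estimate and transfers the results to the path space. Appendix A contains the finite dimensional Eyring–Kramers computation.

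## 2. Setting

### Curvature and the heat kernel

Throughout, $M$ is a compact connected Riemannian manifold without boundary, of dimension $n$, with
$$\mathrm{Ric}\ge\rho>0 .$$
The constants $C,c>0$ depend only on $M$ unless stated otherwise. Let $p_s$ be the heat kernel of $\frac12\Delta$. For $s\le1$ and $d=d(z,y)$ we have, by [LY86] and [Hsu99],
$$c\,s^{-n/2}e^{-Cd^2/s}\le p_s(z,y)\le Cs^{-n/2}e^{-cd^2/s},\tag{2.1}$$
$$|\nabla^j_z\log p_s(z,y)|\le C\big(d/s+s^{-1/2}\big)^j,\qquad j=1,2.\tag{2.2}$$
Let $r_0$ be half the injectivity radius. On $\{d\le r_0\}$,
$$p_s=(2\pi s)^{-n/2}e^{-d^2/2s}k_s,\qquad k_s\to k_0\ \text{ in }C^2\text{ as }s\to0,\tag{2.3}$$
where $k_0=1+O(d^2)$ is smooth and positive [Lud19]. By (2.1) and the strong Markov property, Brownian motion leaves a ball of radius $r$ around its starting point before time $s\le1$ with probability at most $Ce^{-cr^2/s}$.

### The Brownian bridge and its Ornstein–Uhlenbeck operator

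Fix $x,y\in M$ and $T\le1$. Let $X$ be the canonical process, $(\mathcal F_t)$ its filtration, and $P$ the Wiener measure started at $x$. The bridge $\mu$ has density $p_{T-t}(X_t,y)/p_T(x,y)$ with respect to $P$ on $\mathcal F_t$, for $t<T$. Its time reversal is the bridge from $y$ to $x$.

Put $d_t=d(X_t,y)$. By (2.1), each half of the bridge, read from its fixed end, has density at most $Ce^{Cd_0^2/T}$ with respect to Wiener measure. Hence
$$\mathbb E_\mu\exp\frac{c\,d_t^2}{T-t}\le Ce^{Cd_0^2/T},\qquad 0\le t<T.\tag{2.4}$$

Under $\mu$, the process $X$ is a semimartingale on $[0,T]$, see [Bis84, Dri94]. Let $U_t:\mathbb R^n\to T_{X_t}M$ be its horizontal lift and $b$ its anti-development. Tensors along the path are read in the frame $U_t$. For a smooth cylinder function $F=F(X_{t_1},\dots,X_{t_k})$, with $0<t_1<\dots<t_k<T$, set
$$\dot D_tF=\sum_j\Big(1_{t<t_j}-\frac{t_j}T\Big)U_{t_j}^{-1}\nabla_jF,\qquad |DF|^2=\int_0^T|\dot D_tF|^2dt .$$
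Thus $DF\in H^1_0([0,T];\mathbb R^n)$ and $\langle DF,h\rangle=\sum_j\langle\nabla_jF,U_{t_j}h(t_j)\rangle$. The form $\mathcal E(F)=\mathbb E_\mu|DF|^2$ is closable and its closure is a Dirichlet form [Dri94, CLW11]. Its non-negative generator is $\mathcal L_T$.

We also use the following identity, which is checked by expanding the squares:
$$\int_0^T|W_tF|^2dt=|DF|^2,\qquad\text{where}\quad W_tF=\sum_{t_j>t}\frac{T-t_j}{T-t}\,U_{t_j}^{-1}\nabla_jF.\tag{2.5}$$

### Geodesics and the expected limits

For a path $\gamma:[0,1]\to M$ from $x$ to $y$, let $E(\gamma)=\frac12\int_0^1|\dot\gamma|^2$. At a geodesic, in a parallel frame, the Hessian of $E$ is the operator $S_\gamma$ on $H_0^1([0,1];\mathbb R^n)$ given by
$$\langle S_\gamma h,h\rangle=\int_0^1\big(|\dot h|^2-\langle R(h,\dot\gamma)\dot\gamma,h\rangle\big)dt .$$
The embedding $H^1_0\subset L^2$ is Hilbert–Schmidt, so $S_\gamma-I$ is trace class. We write $\det S_\gamma$ for the Fredholm determinant and $\zeta_1(\gamma)\le\zeta_2(\gamma)\le\dots\le1$ for the min–max values.

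Let $E_*=2\pi^2(n-1)/\rho$. Myers' test fields, used on $[0,1]$ and on its two halves, show that a geodesic with $E(\gamma)>E_*$ has $\zeta_1(\gamma)<-1$ and index at least $2$.

The explicit limits require the following hypothesis, which holds for almost every $y$.

**(NC)** The points $x$ and $y$ are not conjugate along any geodesic.

Under (NC), each $S_\gamma$ is invertible and each sublevel set of $E$ contains finitely many geodesics.

**Definition 2.1 (Harmonic levels).** For a geodesic $\gamma$ and a finitely supported sequence $\mathbf n$ of non-negative integers, let
$$e(\gamma,\mathbf n)=\sum_i\big(\zeta_i(\gamma)^-+n_i|\zeta_i(\gamma)|\big),\qquad \zeta^-=\max(-\zeta,0).$$
Let $e_k$ be the infimum of the numbers $t$ such that $e(\gamma,\mathbf n)\le t$ for at least $k+1$ pairs $(\gamma,\mathbf n)$.

A minimizing geodesic shows that $e_k\le1$. Hence geodesics with $E>E_*$ do not affect $e_k$.

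Let $\mathcal G_0$ and $\mathcal G_1$ be the finite sets of geodesics of index $0$ and $1$. The two descending directions at $\gamma\in\mathcal G_1$ lead into two components of $\{E<E(\gamma)\}$, possibly equal. Choose local minimizers $\gamma^+,\gamma^-\in\mathcal G_0$, one in each. This defines a graph with vertices $\mathcal G_0$ and edges $\mathcal G_1$. By Morse theory [Mil63], two vertices in $\{E<t\}$ lie in the same component of that set exactly when they are joined by edges of energy less than $t$. The graph is therefore connected if $M$ is simply connected.

**Definition 2.2 (Tunnelling rates).** Put $\mathsf w(\gamma)=|\det S_\gamma|^{-1/2}e^{-E(\gamma)/T}$. Let $0=\ell_0(T)\le\ell_1(T)\le\cdots$ be the eigenvalues of the form
$$\mathcal Q(a)=\sum_{\gamma\in\mathcal G_1}\frac{|\zeta_1(\gamma)|}{2\pi}\,\mathsf w(\gamma)\big(a(\gamma^+)-a(\gamma^-)\big)^2$$
with respect to the norm $\|a\|_{\mathsf w}^2=\sum_{\gamma\in\mathcal G_0}\mathsf w(\gamma)a(\gamma)^2$.

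If the graph is connected, then $e^{E_*/T}\ell_1(T)$ stays bounded away from $0$.

## 3. The finite dimensional case

### 3.1 A quadratic example

Take $E(z)=\zeta z^2/2$ on $\mathbb R$. The form $T\int(f')^2e^{-E/T}$ has generator $-T\partial_z^2+\zeta z\partial_z$. Its eigenvalues are $j\zeta$ if $\zeta>0$ and $(j+1)|\zeta|$ if $\zeta<0$, for $j\in\mathbb N$. This explains Definition 2.1. It also shows that a very unstable critical point carries no low eigenfunction, which is what we must prove for all long geodesics at once.

### 3.2 Broken geodesics

For $z\in M^{m-1}$ put $z_0=x$, $z_m=y$, $l_j=d(z_j,z_{j+1})$, and
$$E_m(z)=\frac m2\sum_{j=0}^{m-1}l_j^2,\qquad \mathcal N=\{E_m<A\}.$$
We always take $m$ so large that $2A/m<r_0^2$. A point of $\mathcal N$ is then a broken geodesic of energy $E_m$. By [Mil63, §16], the sublevel sets of $E_m$ in $\mathcal N$ are deformation retracts of those of $E$. The critical points of $E_m$ are the geodesics, with the same index and nullity, and its Hessian is the index form on broken Jacobi fields.

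Let $\Pi_j$ be parallel transport along the segment from $z_j$ to $z_{j+1}$. We equip $\mathcal N$ with the metric
$$\mathfrak g(v)=m\sum_{j=0}^{m-1}|v_{j+1}-\Pi_jv_j|^2,\qquad v_0=v_m=0,$$
in the spirit of [AD99]. In a parallel frame its matrix does not depend on $z$, so its volume is a constant multiple of the product volume. Also $\max_j|v_j|^2\le\mathfrak g(v)$.

Let $\lambda_k^{m,A}(T)$, $k\ge0$, be the Dirichlet eigenvalues on $\mathcal N$ of the form
$$T\int|df|_{\mathfrak g}^2\,e^{-E_m/T}d\mathrm{vol}_{\mathfrak g}\qquad\text{in }L^2(e^{-E_m/T}d\mathrm{vol}_{\mathfrak g}).$$

At a geodesic $\gamma$, piecewise affine interpolation in a parallel frame embeds $(T_\gamma\mathcal N,\mathfrak g)$ isometrically in $H^1_0$. Let $S_\gamma^m$ be the Hessian of $E_m$, extended by the identity on the orthogonal complement.

**Proposition 3.1.** *As $m\to\infty$, $S^m_\gamma-S_\gamma\to0$ in trace norm.*

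**Proof.** Write $I_\gamma$ for the index form. Let $h$ be piecewise affine, let $J$ be the broken Jacobi field with the same values at the nodes, and put $q=J-h$. Since $q$ vanishes at the nodes,
$$I_\gamma(J,q)=0,\qquad\int\langle\dot h,\dot q\rangle=0,\qquad\|q\|_{L^2}\le\|q\|/m .$$
For large $m$ it follows that $\frac12\|q\|^2\le I_\gamma(q,q)=-I_\gamma(h,q)\le C_\gamma\|h\|\|q\|/m$. Therefore
$$0\le I_\gamma(h,h)-I_\gamma(J,J)=I_\gamma(q,q)\le C_\gamma\|h\|^2/m^2 .$$
Let $\mathsf P_m$ be the projection onto piecewise affine functions. The operator $S_\gamma^m-I-\mathsf P_m(S_\gamma-I)\mathsf P_m$ has norm $O(m^{-2})$ and rank at most $nm$. Finally $\mathsf P_m\to I$ strongly and $S_\gamma-I$ is trace class. ∎

### 3.3 Convergence of the eigenvalues

**Proposition 3.2.** *Assume (NC), and let $A>2E_*+2$ not be the energy of a geodesic.*

1. *For each $k$, $\lambda_k^{m,A}(T)$ has a limit $e_k^m$ as $T\to0$, and $e_k^m\to e_k$ as $m\to\infty$.*
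2. *If $M$ is simply connected and $1\le k<|\mathcal G_0|$, then*
$$\lim_{m\to\infty}\limsup_{T\to0}\big|\lambda_k^{m,A}(T)/\ell_k(T)-1\big|=0 .$$

**Proof.** Conjugation by $e^{-E_m/2T}$ gives the Dirichlet Schrödinger operator $-T\Delta+\frac1{4T}|dE_m|^2-\frac12\Delta E_m$. Its wells are non-degenerate and interior. The harmonic approximation theorem [Sim83, HS84] says that its $k$-th eigenvalue converges to the $k$-th eigenvalue $e_k^m$ of the direct sum of the quadratic models at the wells.

By Section 3.1, $\min(e_k^m,1)$ is the number obtained from Definition 2.1 with the operators $S^m_\gamma$, for $E(\gamma)<A$. By Proposition 3.1 and (NC), the ratios of the min–max values of $S_\gamma^m$ and $S_\gamma$ tend to $1$, uniformly in the index. Hence $\min(e_k^m,1)\to e_k$.

At a minimizing geodesic, $S^m_\gamma-I$ is bounded in trace norm while $\dim\mathcal N\to\infty$. So arbitrarily many eigenvalues of the Hessian of $E_m$ are close to $1$, and $\limsup_me_k^m\le1$. This proves the first statement. The second is proved in Appendix A. ∎

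## 4. The infinite dimensional case

### 4.1 The example of the sphere

On the unit sphere, let $d(x,y)=\pi\theta$ with $0<\theta<1$. At a geodesic of length $L$, the eigenvalues of $S_\gamma$ other than $1$ are $1-L^2/(j\pi)^2$ for $j\ge1$, each with multiplicity $n-1$. The minimizing geodesic gives
$$e_1=\dots=e_{n-1}=1-\theta^2 .$$
The geodesic of length $\pi(2-\theta)$ contributes the level $(n-1)(1-\theta)(3-\theta)$. This is less than $1$ for $\theta$ close to $1$, so unstable geodesics do appear among the limits.

### 4.2 Newton's equation for a tilted bridge

Let $G=G(X_{t_1},\dots,X_{t_k})$ be a positive smooth cylinder function with $\mathbb E_\mu G=1$, and let $Q=G\mu$. In Sections 4.2 and 4.3, $\|\cdot\|$ is the norm of $L^2(Q)$. Put
$$H=\mathbb E_Q\log G,\qquad \mathsf h=H+\frac1T,\qquad g_t=\dot D_t\log G,\qquad \mathcal I=\int_0^T\|g_t\|^2dt .$$

For $t<T$, the density of $Q$ with respect to $P$ on $\mathcal F_t$ is $\psi_t(X_t)$, where $\psi_t$ also depends smoothly on the parameters $X_{t_j}$, $t_j\le t$. For $t\ge t_k$ we have $\psi_t=G\,p_{T-t}(\cdot,y)/p_T(x,y)$. Between the times $t_j$ we have $\partial_t\psi+\frac12\Delta\psi=0$, and at those times
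$$\psi_{t_j-}(z_1,\dots,z_{j-1};z)=\psi_{t_j}(z_1,\dots,z_{j-1},z;z).\tag{4.1}$$
The Föllmer drift [Föl86] of $Q$ is $u_t=U_t^{-1}\nabla\log\psi_t(X_t)$, and $B=b-\int u\,dt$ is a Brownian motion under $Q$.

Let $u^0$ be the drift for $G=1$. Girsanov's theorem gives $\int_0^T\|u_t-u^0_t\|^2dt=2H$. By (2.2), (2.4) and the entropy inequality, $\|u_t^0\|^2\le C\mathsf h/(T-t)$. Consequently, for $s\le t\le T$ and any adapted matrix process with $|\Gamma|\le1$,
$$\int_s^T\|u_r\|\,dr+\Big\|\int_s^t\Gamma\,db\Big\|\le C\sqrt{(T-s)\,\mathsf h}.\tag{4.2}$$

The vector field $\varphi$ of [CCG20] is the drift of an entropic interpolation. Its analogue here is
$$\varphi_t=u_t-\mathbb E_Q[g_t|\mathcal F_t].$$
We also set
$$\xi_s=\frac{b_T-b_s}{T-s}-\frac12\int_s^T\frac{T-t}{T-s}\,\mathrm{Ric}\,db_t .$$

The identities below are forms of the Bismut–Driver integration by parts [Bis84, Dri94]. We prove them directly, since the signs matter.

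**Lemma 4.1.**

1. *(Newton's equation.) The process $N_t=\varphi_t-\frac12\int_0^t\mathrm{Ric}\,u_r\,dr$ is a continuous $Q$-martingale on $[0,T)$.*
2. *For $s<T$, $u_s=\mathbb E_Q[\xi_s+W_s\log G\,|\,\mathcal F_s]$.*
3. *Let $\eta$ be a real, continuous, piecewise affine function with $\eta(0)=\eta(T)=0$, and let $\kappa$ be a real step function. Put $Y_t=\int_0^t\eta\,\mathrm{Ric}\,db+\frac14\int_0^t\eta\,\nabla\mathrm{Scal}\,dr$. Then*
$$\mathbb E_Q\Big\langle\int_0^T\!\big(\dot\eta+\tfrac12\eta\,\mathrm{Ric}\big)db-\int_0^T\!\dot\eta\,g\,dt,\ \int_0^T\!\kappa\,db\Big\rangle=\mathbb E_Q\int_0^T\!\kappa\,\big(n\dot\eta+\tfrac12\eta\,\mathrm{Scal}+\langle Y,u\rangle\big)dt.\tag{4.3}$$

**Proof.** Put $g^j=U_{t_j}^{-1}\nabla_j\log G$. For $t\ge t_j$ the process $\nabla_j\psi_t(X_t)$ is a $P$-martingale. Hence
$$g^j_t:=U_{t_j}^{-1}\nabla_j\log\psi_t(X_t)=\mathbb E_Q[g^j|\mathcal F_t].$$
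Let $\Box=\operatorname{tr}\nabla^2$. Bochner's formula gives $(\partial_t+\frac12\Box)\nabla\psi=\frac12\mathrm{Ric}\,\nabla\psi$. So, between the times $t_j$,
$$du=\tfrac12\mathrm{Ric}\,u\,dt+\nabla^2\log\psi\,dB .$$
By (4.1), $u$ jumps by $-g^j_{t_j}$ at $t_j$. Since $g_t=g_0-\sum_{t_j\le t}g^j$, we have $\varphi_t=u_t+\sum_{t_j\le t}g^j_t-\mathbb E_Q[g_0|\mathcal F_t]$. This proves the first statement.

The same computation shows that, for any continuous piecewise affine $\eta$,
$$\Theta_t=\int_0^t\big(\dot\eta+\tfrac12\eta\,\mathrm{Ric}\big)db-\eta(t)u_t-\sum_{t_j\le t}\eta(t_j)g^j_t$$
is a continuous $Q$-martingale. It satisfies $d\Theta=\Sigma\,dB$ with
$$\Sigma=\dot\eta I+\tfrac12\eta\,\mathrm{Ric}-\eta\nabla^2\log\psi-\sum_{t_j\le t}\eta(t_j)\nabla\nabla_j\log\psi.\tag{4.4}$$
If $\eta(T)=0$, then $\|\eta(t)u_t\|\to0$ as $t\to T$, because $u=u^0$ after $t_k$. By (4.2), $\Theta_t$ then converges in $L^2(Q)$. For $\eta(t)=(T-t)/(T-s)$, the identity $\mathbb E_Q[\Theta_T-\Theta_s|\mathcal F_s]=0$ is the second statement.

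For the third, note that $\sum_j\eta(t_j)g^j=\int\dot\eta g\,dt$. By Itô's formula, the left side of (4.3) equals $\int_0^T\kappa\,\mathbb E_Q[\langle\Theta,u\rangle+\operatorname{tr}\Sigma]\,dt$. Put
$$\Xi_r=\int_0^r\big(\dot\eta-\tfrac12\eta\,\mathrm{Ric}\big)db-\tfrac14\int_0^r\eta\,\nabla\mathrm{Scal}.$$
For a vector field $V$ depending on the parameters $X_{t_j}$, $t_j\le r$, define, at the point $X_r$,
$$\mathcal M_r(V)=\langle\Xi_r,U_r^{-1}V\rangle-\eta(r)\operatorname{div}V-\sum_{t_j\le r}\eta(t_j)\operatorname{tr}\big(U_r^{-1}(\nabla_jV)U_{t_j}\big).$$
Expanding the second derivatives of $\log\psi$ in (4.4) gives
$$\psi_t\big(\langle\Theta,u\rangle+\operatorname{tr}\Sigma-n\dot\eta-\tfrac12\eta\,\mathrm{Scal}-\langle Y,u\rangle\big)=\mathcal M_t(\nabla\psi_t).$$
It remains to show that the right side has mean zero under $P$.

For $r\le t$, let $V_r$ solve $(\partial_r+\frac12\Box)V=0$ with $V_t=\nabla\psi_t$ and the matching rule (4.1). Then $U_r^{-1}V_r$ and the traces in the last sum are $P$-martingales. The rule (4.1) makes $\mathcal M_r(V_r)$ continuous at each $t_j$. We have
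$$\operatorname{div}\Box V=\Delta\operatorname{div}V+\operatorname{div}(\mathrm{Ric}\,V),\qquad\operatorname{div}(\mathrm{Ric}\,V)=\langle\mathrm{Ric},\nabla V\rangle+\tfrac12\langle\nabla\mathrm{Scal},V\rangle .$$
Hence $\langle\Xi_r,U_r^{-1}V_r\rangle$ and $\eta\operatorname{div}V_r$ have the same drift, namely $\dot\eta\operatorname{div}V-\frac12\eta\operatorname{div}(\mathrm{Ric}\,V)$. So $\mathcal M_r(V_r)$ is a $P$-martingale, and it starts from $0$. ∎

We record a linear form of the second statement. For a cylinder function $F$, let $F_t=\mathbb E_\mu[F|\mathcal F_t]$, and let $\nabla F_t$ be its gradient in the current position. Since $U_t^{-1}\nabla G_t=G_t(u_t-u_t^0)$, we obtain
$$U_t^{-1}\nabla F_t=\mathbb E_\mu[W_tF|\mathcal F_t]+\operatorname{Cov}_\mu(F,\xi_t\,|\,\mathcal F_t)\tag{4.5}$$
for $F=G$, and then for all $F$ by linearity. At $t=0$ this is the derivative of $\mathbb E_\mu F$ in the starting point.

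### 4.3 A Riccati estimate

For entropic interpolations, [CCG20] uses the fact that $\phi'\ge a\phi^2$ on $[0,T]$ forces $\phi(t)\le1/(a(T-t))$. We prove a finite difference version of this inequality for $\|\varphi_t\|$.

**Proposition 4.2.** *There is $T_0>0$, depending only on $M$, such that for $T\le T_0$ and $s<T$,*
$$\|\varphi_s\|\le\frac{C\sqrt{1+\mathcal I}}{T-s}.$$

**Proof.** Write $\Phi(t)=\|\varphi_t\|$. Fix $\delta>0$ with $s+\delta<T$, and put
$$\Phi=\Phi(s),\qquad J=\frac{\sqrt{1+\mathcal I}}\delta,\qquad \sigma=\|N_{s+\delta}-N_s\|,\qquad e^2=\frac1\delta\int_s^{s+\delta}\|u_t-\varphi_s\|^2dt .$$
Newton's equation gives
$$e\le\sigma+J+C\delta(\Phi+e).\tag{4.6}$$

Apply (4.3) with $\eta$ the tent function of height $1$ on $[s,s+\delta]$, and $\kappa=\dot\eta$. Since $\langle p+q,p\rangle\ge-\frac14|q|^2$, the left side is at least
$$-\frac14\Big\|\frac12\int\eta\,\mathrm{Ric}\,db-\int\dot\eta g\,dt\Big\|^2\ge-C\delta\big(J^2+\delta(\Phi+e)^2\big).$$
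The first two terms on the right side contribute at most $C\delta J^2$.

For the third term, write $Y=Y^0+Y^1$ with $Y^0_t=\int_s^t\eta\,\mathrm{Ric}\,\varphi_s\,dr$. Then $\|Y^0_t\|\le C\delta\Phi$ and $\|Y^1_t\|\le C(\sqrt\delta+\delta e)\le C\delta(J+e)$. An integration by parts gives the main term,
$$\int\dot\eta\,\langle Y^0_t,\varphi_s\rangle\,dt=-\int\eta^2\langle\mathrm{Ric}\,\varphi_s,\varphi_s\rangle\,dt\le-\frac{\rho\delta}3|\varphi_s|^2 .$$
The terms $\langle Y^0,u-\varphi_s\rangle$ and $\langle Y^1,u\rangle$ contribute at most $C\delta(J+e)(\Phi+e)$. Therefore
$$\frac\rho3\,\Phi^2\le C\big(J^2+\delta(\Phi+e)^2+(J+e)(\Phi+e)\big).$$
For small $T_0$ this implies $\Phi\le C(J+e)$. By (4.6) it then implies $\Phi^2\le C(J^2+\sigma^2)$.

On the other hand, Newton's equation and $\mathrm{Ric}\ge0$ show that $\Phi$ is monotone up to the force term:
$$\Phi(s+\delta)^2-\Phi(s)^2=\sigma^2+\mathbb E_Q\int_s^{s+\delta}\langle\mathrm{Ric}\,u_t,\varphi_t\rangle\,dt\ge\sigma^2-C\mathcal I .$$
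Eliminating $\sigma$, we find $\theta<1$, depending only on $M$, such that
$$\Phi(s)^2\le\theta\,\Phi(s+\delta)^2+C(1+\mathcal I)/\delta^2 .$$
Choose $q<1$ with $q^2>\theta$, and iterate with the steps $\delta_i=\frac12(T-s)(1-q)q^i$, $i\ge0$. The series $\sum\theta^iq^{-2i}$ converges. The remainder tends to $0$ because $\Phi$ is bounded on $[0,(T+s)/2]$. ∎

We next turn this into a bound on the entropy. The intermediate inequality (4.8) is a logarithmic Sobolev inequality with a potential, of the type introduced by Gross [Gro91]; see also [GM98]. What we need is the order $1/T$ of the constants once the potential is removed.

**Proposition 4.3.** *For $T$ small enough, depending only on $M$, we have $H\le C(1+\mathcal I)/T$.*

**Proof.** Put $\beta_s=b_T-b_s$, $\Psi(s)=\|\beta_s\|^2$ and $w_s=W_s\log G$. Apply (4.3) with $\kappa=1_{[s,T]}$, and with $\eta$ vanishing on $[0,s-\epsilon]$, equal to $1$ at $s$, and affine on $[s-\epsilon,s]$ and on $[s,T]$.

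By (4.2), the right side is $-n+O((T-s+\epsilon)\mathsf h)$. The left side is
$$\epsilon^{-1}\mathbb E_Q\langle b_s-b_{s-\epsilon},\beta_s\rangle-\mathbb E_Q\langle\xi_s+w_s,\beta_s\rangle,$$
up to a bounded term that tends to $0$ with $\epsilon$ when $s$ is not one of the $t_j$. Moreover, locally uniformly in $s<T$,
$$\Psi(s-\epsilon)-\Psi(s)=2\,\mathbb E_Q\langle b_s-b_{s-\epsilon},\beta_s\rangle+n\epsilon+o(\epsilon).$$
So $\Psi$ is locally Lipschitz on $[0,T)$, and almost everywhere
$$\Psi'(s)=n-2\,\mathbb E_Q\langle\xi_s+w_s,\beta_s\rangle+O((T-s)\mathsf h),$$
with an implied constant depending only on $M$.

Write $\beta_s=(T-s)(\xi_s+r_s)$, where $\|r_s\|^2\le C\mathsf h$ by (4.2). Completing the square,
$$\frac d{ds}\frac{\Psi(s)}{T-s}=\frac n{T-s}-\|\xi_s+w_s\|^2+\|w_s-r_s\|^2+O(\mathsf h).$$
Lemma 4.1 gives $\|u_s\|\le\|\xi_s+w_s\|$, and (2.5) gives $\int\|w_s\|^2ds=\mathcal I$. Hence
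$$\int_0^t\|u_s\|^2ds\le n\log\frac T{T-t}+\frac{\|b_T\|^2}T+2\mathcal I+CT\mathsf h.\tag{4.7}$$

For $t>t_k$, Girsanov's theorem and (2.1) give
$$H=\frac12\int_0^t\|u_s\|^2ds-\mathbb E_Q\log\frac{p_{T-t}(X_t,y)}{p_T(x,y)}\le\frac12\int_0^t\|u_s\|^2ds-\frac n2\log\frac T{T-t}+C+\frac{C\,\mathbb E_Qd_t^2}{T-t}.$$
Under $Q$, the law of $X_t$ has density $q_t\,p_{T-t}(\cdot,y)$, where $q_t(z)=\mathbb E_P[G\,p_{t-t_k}(X_{t_k},z)]/p_T(x,y)$. This function is continuous up to $t=T$, and $q_T(y)=1$. So by (2.1) the last term has upper limit at most $C$ as $t\to T$. The logarithms cancel when we insert (4.7), and we get
$$H\le\frac{\|b_T\|^2}{2T}+\mathcal I+CT\mathsf h+C.\tag{4.8}$$

Let $\vartheta\in(0,1)$. Use Proposition 4.2 on $[0,(1-\vartheta)T]$ and (4.2) on the remaining interval. This gives
$$\|b_T\|\le\sqrt{nT}+\sqrt{T\mathcal I}+C\sqrt{1+\mathcal I}\,\log(1/\vartheta)+C\sqrt{\vartheta T\mathsf h}.$$
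Thus $H\le C_\vartheta(1+\mathcal I)/T+C(\vartheta+T)(H+1/T)$. Taking $\vartheta$ and $T$ small concludes the proof. ∎

**Corollary 4.4.** *For $T$ small enough, every $F$ in the spectral subspace of $\mathcal L_T$ for $[0,1]$ satisfies $\|F\|_{L^4(\mu)}\le e^{C/T}\|F\|_{L^2(\mu)}$.*

**Proof.** Apply Proposition 4.3 to $G$ proportional to $F^2+\epsilon$, with $F$ a cylinder function, and let $\epsilon\to0$. By closure,
$$\operatorname{Ent}_\mu(F^2)\le a\big(\mathcal E(F)+\mathbb E_\mu F^2\big),\qquad a=C/T,$$
on the domain of $\mathcal E$. By Gross's theorem [BGL14, §5.2], this inequality implies $\|e^{-t\mathcal L_T}\|_{2\to4}\le e^{a/4}$ for $t=\frac a4\log3$. On the given spectral subspace, $e^{t\mathcal L_T}$ has norm at most $e^t$. ∎

### 4.4 Bridges between nearby points

In this section expectations are taken under $\mu$. We write $\Pi$ for parallel transport along the minimizing geodesic from $x$ to $y$.

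**Lemma 4.5.** *There is $r_1\in(0,r_0)$ such that, if $d_0\le r_1$ and $T\le1$,*
$$T\operatorname{Var}(\xi_0)+\mathbb E\,|U_TU_0^{-1}-\Pi|^2\le C(d_0^2+T)^2 .$$

**Proof.** By (2.4), for $r_1$ small,
$$\mathbb E\,\frac{d_t^4}{(T-t)^2}\le C\Big(1+\frac{d_0^2}T\Big)^2,\qquad\mu(d_t>r_0)\le Ce^{-c/(T-t)}.\tag{4.9}$$
Take $G=1$ and $\eta=1-t/T$ in (4.4). Then $\Theta_T=-\xi_0$, so $\operatorname{Var}(\xi_0)=\mathbb E\int_0^T|\Sigma|^2dt$. By (2.3) and (2.2),
$$T|\Sigma_t|=\big|I+(T-t)\nabla^2\log p_{T-t}-\tfrac12(T-t)\mathrm{Ric}\big|\le C\Big(d_t^2+T+\frac{1_{d_t>r_0}}{T-t}\Big).$$
The variance bound now follows from (4.9).

Extend a unit vector at $y$ by radial parallel transport on the ball of radius $r_0$, and then to a smooth field $V$ on $M$. We can arrange that $|\nabla V|\le Cd(\cdot,y)$ and $|\Box V|\le C$. Itô's formula gives
$$U_T^{-1}V(y)-U_0^{-1}V(x)=\int_0^T\nabla V\,(dB+u^0dt)+\frac12\int_0^T\Box V\,dt .$$
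By (2.2), $d_t|u_t^0|\le C(1+d_t^2/(T-t))$. So by (4.9) the right side has $L^2$ norm at most $C(d_0^2+T)$. ∎

The next lemma is a version of [CLW11, Prop. 3.2] with an almost sharp constant.

**Lemma 4.6.** *For every $\varepsilon\in(0,1)$ there is $c_\varepsilon>0$ with the following property. If $d_0\le c_\varepsilon$ and $T\le c_\varepsilon$, there is an event $\mathcal B$ with $\mu(\mathcal B)\le e^{-c_\varepsilon/T}$ such that, for all cylinder functions $F$,*
$$\operatorname{Var}(F)\le(1+\varepsilon)\,\mathcal E(F)+2\,\mathbb E[F^21_{\mathcal B}].$$

**Proof.** Let $R\le r_1$. Let $\varsigma$ be the first time $t<T$ at which $d_t^4\ge R^4(T-t)/T$, with $\varsigma=T$ if there is none, and put $\mathcal B=\{\varsigma<T\}$. For $t<\varsigma$, the Markov property and Lemma 4.5 give $\operatorname{Var}(\xi_t|\mathcal F_t)\le C(R^4/T+T)$.

Put $\mathcal V_t=\operatorname{Var}(F|\mathcal F_t)$. By (4.5), for $t<\varsigma$,
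$$|\nabla F_t|^2\le\big(1+\tfrac\varepsilon3\big)\,\mathbb E[|W_tF|^2|\mathcal F_t]+\Lambda\mathcal V_t,\qquad\Lambda=\frac C\varepsilon\Big(\frac{R^4}T+T\Big).$$
The process $\mathcal V_t+\int_0^t|\nabla F_s|^2ds$ is a martingale. Applying Itô's formula to $e^{\Lambda t}\mathcal V_t$ up to time $\varsigma$ and using (2.5), we get
$$\mathcal V_0\le e^{\Lambda T}\Big(\big(1+\tfrac\varepsilon3\big)\mathcal E(F)+\mathbb E\mathcal V_\varsigma\Big).$$
Since $\mathcal V_T=0$, we have $\mathbb E\mathcal V_\varsigma\le\mathbb E[F^21_{\mathcal B}]$. Fix $R$ so that $e^{\Lambda T}\le1+\varepsilon/3$ for small $T$.

Suppose $d_0\le R/4$. If $\varsigma\le T/2$, the first half of the path moves at least $R/2$ away from $x$. If $T-\varsigma\in[2^{-i-1}T,2^{-i}T]$ with $i\ge1$, the reversed path moves at least $R\,2^{-(i+1)/4}$ away from $y$ within time $2^{-i}T$. Comparing each half with Wiener measure,
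$$\mu(\mathcal B)\le Ce^{Cd_0^2/T}\sum_{i\ge0}e^{-cR^22^{i/2}/T}.$$
This is at most $e^{-c_\varepsilon/T}$ if $c_\varepsilon$ is small enough. ∎

### 4.5 Convergence of the eigenvalues

We return to arbitrary $x,y$, and recall the standing assumption $\mathrm{Ric}>0$.

**Theorem 4.7 (Reduction to broken geodesics).** *Let $\alpha\in(0,1)$ and $K>0$. If $A$ is large enough, then $m$ is large enough, and then $T$ is small enough, we have for all $k\ge0$*
$$\min\Big\{1-\alpha,\ (1-\alpha)\lambda_k^{m,A}(T)-e^{-K/T}\Big\}\le\lambda_k(T)\le(1+\alpha)\lambda_k^{m,A}(T).$$
*In particular, the spectrum of $\mathcal L_T$ in $[0,1-\alpha)$ consists of finitely many eigenvalues of finite multiplicity.*

**Proof.** Fix $\varepsilon>0$, small compared with $\alpha^2$. Put $\tau=T/m$ and $Z=(X_\tau,\dots,X_{(m-1)\tau})$, and let $\nu$ be the law of $Z$. Given $Z=z$, the path consists of $m$ independent bridges of lifetime $\tau$.

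*Step 1: the measure and the metric.* By (2.3), the density of $\nu$ on $\mathcal N$ is proportional to $e^{-E_m/T}\prod_jk_\tau(z_j,z_{j+1})$. As $T\to0$, the product converges uniformly to a function equal to $1+O(A/m)$. Up to a factor $1\pm\varepsilon$, we may therefore compute $\lambda_k^{m,A}$ with the form $\mathcal D(f)=T\int|df|^2_{\mathfrak g}\,d\nu$ in $L^2(\nu)$.

On $\mathcal N$ we have
$$m\sum_j(l_j^2+\tau)^2\le\frac{8A^2}m+2T^2,\tag{4.10}$$
which can be made as small as we wish. Define $\mathfrak g^X$ like $\mathfrak g$, with $\Pi_j$ replaced by $\Pi^X_j=U_{(j+1)\tau}U_{j\tau}^{-1}$, and put $\omega^2=m\sum_j|\Pi_j^X-\Pi_j|^2$. Both metrics dominate $\max_j|v_j|^2$, so the triangle inequality gives the first part of
$$(1+\omega)^{-2}\mathfrak g\le\mathfrak g^X\le(1+\omega)^2\mathfrak g,\qquad\mathbb E[\omega^2|Z]\le\varepsilon^2\quad\text{on }\mathcal N.\tag{4.11}$$
The second part follows from Lemma 4.5 and (4.10).

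*Step 2: the upper bound.* If $f\in C_c^\infty(\mathcal N)$ and $F=f(Z)$, then $|DF|^2=T|df|^2_{\mathfrak g^X}$. By (4.11), $\mathcal E(F)\le(1+\varepsilon)^2\mathcal D(f)$. The min–max principle gives the upper bound.

*Step 3: conditioning on $Z$.* Let $F$ be a cylinder function and put $f(z)=\mathbb E[F|Z=z]$. Decompose $DF=D'F+D''F$ orthogonally, where $D'F$ is piecewise affine and $D''F$ vanishes at the nodes. Then $|D''F|^2$ is the sum of the squared gradients of $F$ on the $m$ short bridges.

For large $m$, Lemma 4.6 applies to each of these bridges when $Z\in\mathcal N$. Let $\mathcal B$ be the event that $E_m(Z)\ge A-1$, or that $Z\in\mathcal N$ and one of the $m$ exceptional events of that lemma occurs. Tensorization of the variance gives, on $\mathcal N$,
$$\operatorname{Var}(F|Z)\le(1+\varepsilon)\,\mathbb E[|D''F|^2|Z]+2m\,\mathbb E[F^21_{\mathcal B}|Z].\tag{4.12}$$

To differentiate $f$ in $z_j$ we follow [Ebe03a]. We apply (4.5) at time $0$ to the bridge leaving $z_j$ and to the time reversal of the bridge arriving at $z_j$. Call $\xi_j^+,\xi_j^-\in T_{z_j}M$ the corresponding vectors $\xi_0$. Adding the explicit derivative of $F$ in $z_j$ and summing over $j$, we obtain
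$$df(v)=\mathbb E[\langle D'F,h\rangle|Z]+\operatorname{Cov}\Big(F,\sum_j\langle\xi_j^++\xi_j^-,v_j\rangle\,\Big|\,Z\Big).$$
Here $h$ is piecewise affine with $h(j\tau)=U_{j\tau}^{-1}v_j$, so that $\|h\|^2=\mathfrak g^X(v)/T$.

Given $Z$, the pairs $(\xi_j^+,\xi_{j+1}^-)$ are independent. By Lemma 4.5 and (4.10), the sum inside the covariance has conditional variance at most $\varepsilon^2\mathfrak g(v)/T$. The Cauchy–Schwarz inequality and (4.11) give, on $\mathcal N$,
$$\sqrt T\,|df|_{\mathfrak g}\le(1+\varepsilon)\,\mathbb E[|D'F|^2|Z]^{1/2}+\varepsilon\operatorname{Var}(F|Z)^{1/2}.\tag{4.13}$$
By closure, (4.12) and (4.13) extend to the domain of $\mathcal E$.

*Step 4: the exceptional event.* By (2.1) and Lemma 4.6,
$$\mu(\mathcal B)\le C_mT^{-nm/2}e^{-(cA-C)/T}+m\,e^{-c_\varepsilon m/T}.$$
Let $\lambda\le1-\alpha$, and let $F$ be a unit vector of the spectral subspace of $\mathcal L_T$ for $[0,\lambda]$. The constant in Corollary 4.4 does not depend on $A$ or $m$. So, for $A$ and $m$ large and $T$ small,
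$$\mathbb E[F^21_{\mathcal B}]\le e^{C/T}\mu(\mathcal B)^{1/2}\le e^{-2K/T}.$$

*Step 5: the lower bound.* Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ below $A-1$ and to $0$ above $A-\frac12$. For $F$ as in Step 4, put
$$\tilde f=\chi(E_m)f\in H_0^1(\mathcal N),\qquad e'=\mathbb E|D'F|^2,\qquad e''=\mathbb E|D''F|^2 .$$
Then $e'+e''\le\lambda$. Let $\varrho$ denote terms that are $O(e^{-2K/T})$ as $T\to0$, uniformly in $F$ and $\lambda$. Integrating (4.12) and (4.13), and using $f^2=\mathbb E[F^2|Z]-\operatorname{Var}(F|Z)$, we get
$$\int\tilde f^2d\nu\ge1-e''-\varepsilon-\varrho,\qquad\mathcal D(\tilde f)\le e'+C\varepsilon\lambda+\varrho .$$
Now $1-e''\ge\alpha$ and $e'\le\lambda(1-e'')$. Hence the linear map $F\mapsto\tilde f$ is injective on the spectral subspace, and
$$\mathcal D(\tilde f)\le\Big(\big(1+C\varepsilon/\alpha\big)\lambda+\varrho\Big)\int\tilde f^2d\nu .$$
If $\lambda_k(T)<\lambda\le1-\alpha$, that subspace has dimension at least $k+1$. We apply the min–max principle and let $\lambda$ decrease to $\lambda_k(T)$. This gives the lower bound.

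The last assertion holds because $\lambda_k^{m,A}(T)\to\infty$ as $k\to\infty$. ∎

**Theorem 4.8 (Harmonic approximation).** *Let $M$ be compact with positive Ricci curvature, and assume (NC). Then for every $k\ge0$,*
$$\lim_{T\to0}\lambda_k(T)=e_k .$$

**Proof.** Theorem 4.7 and Proposition 3.2 give, for large $A$ and $m$,
$$(1-\alpha)\min(1,e_k^m)\le\liminf_{T\to0}\lambda_k(T)\le\limsup_{T\to0}\lambda_k(T)\le(1+\alpha)e_k^m .$$
Let $m\to\infty$ and then $\alpha\to0$, recalling that $e_k\le1$. ∎

Exactly $|\mathcal G_0|$ of these limits vanish. The next result describes the corresponding eigenvalues.

**Theorem 4.9 (Eyring–Kramers law).** *Assume in addition that $M$ is simply connected. Then for $1\le k<|\mathcal G_0|$,*
$$\lim_{T\to0}\frac{\lambda_k(T)}{\ell_k(T)}=1 .$$

**Proof.** Take $K>E_*$ in Theorem 4.7, so that $e^{-K/T}=o(\ell_k(T))$. Since $\lambda_k(T)\to0$, the term $1-\alpha$ in the minimum plays no role for small $T$. Apply the second part of Proposition 3.2, and let $\alpha\to0$. ∎

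**Remark 4.10.**

- The formula in the introduction is the case of a graph with two vertices. Several local minimizers occur whenever $y$ is close to a cut point of $x$ reached by two non-conjugate minimizing geodesics, for example on an ellipsoid.
- Some geometric hypothesis is necessary, in view of [Ebe02].
- We make no claim about the spectrum above $1$. Our gradient uses the Levi-Civita connection, so the flat connections on path groups are not covered.

## Appendix A. Details about the finite dimensional model

We prove the second part of Proposition 3.2. The argument is classical, compare [BGK05, HKN04, Mic19]. We include it because we use a Dirichlet condition on a level set and allow equal critical values.

By Proposition 3.1, replacing $S_\gamma$ by $S_\gamma^m$ in Definition 2.2 multiplies each $\ell_k(T)$ by a factor that tends to $1$ as $m\to\infty$, uniformly in $T$. We make this replacement and fix $m$. Let $\mathsf d=\dim\mathcal N$, and put
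$$\nu_T=(2\pi T)^{-\mathsf d/2}e^{-E_m/T}\mathrm{vol}_{\mathfrak g},\qquad\mathcal D(f)=T\int|df|^2d\nu_T .$$
A small ball $O_\gamma$ around $\gamma\in\mathcal G_0$ has mass $(1+o(1))\mathsf w(\gamma)$.

Fix $\varepsilon>0$. Near each $\gamma\in\mathcal G_1$, choose Morse coordinates $z=(z_1,z')$ in which $E_m=E(\gamma)+\frac12\sum\zeta_iz_i^2$ and $\mathfrak g$ is Euclidean at the origin. We take the charts disjoint, and so small that Dirichlet integrals in them are Euclidean up to a factor $1\pm\varepsilon$. The prefactor comes from the identity
$$T(2\pi T)^{-\mathsf d/2}e^{-E(\gamma)/T}\,\frac{\int e^{-\sum_{i\ge2}\zeta_iz_i^2/2T}dz'}{\int e^{-|\zeta_1|z_1^2/2T}dz_1}=\frac{|\zeta_1|}{2\pi}\,\mathsf w(\gamma).\tag{A.1}$$

**Lower bound.** Let $f$ lie in the span of the first $|\mathcal G_0|$ eigenfunctions, and let $a(\gamma)$ be its $\nu_T$-average on $O_\gamma$. The next eigenvalue is bounded away from $0$, by the harmonic approximation. Normalized smooth cutoffs of the balls $O_\gamma$ have energy $o(1)$. So they lie within $o(1)$ of that span, and their projections form an almost orthonormal basis of it. Hence $\|a\|_{\mathsf w}=(1+o(1))\|f\|_{L^2(\nu_T)}$.

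At $\gamma\in\mathcal G_1$, take a box $\{|z_1|\le2r,\ |z'|\le r'\}$. Choose $r'$ so small that the two ends $\{r\le\pm z_1\le2r\}$ lie in $\{E_m<E(\gamma)\}$. Let $a^\pm$ be the averages of $f$ on the ends, uniform in $z_1$ and Gaussian in $z'$. Jensen's inequality in $z'$, the Cauchy–Schwarz inequality in $z_1$ and (A.1) show that the box contributes to $\mathcal D(f)$ at least
$$(1-2\varepsilon)\,\frac{|\zeta_1|}{2\pi}\,\mathsf w(\gamma)\,(a^+-a^-)^2 .$$
Each end lies, together with $O_{\gamma^\pm}$, in a fixed connected smooth domain on which $E_m\le E(\gamma)-\delta$ for some $\delta>0$. The unweighted Poincaré inequality on this domain gives
$$\mathsf w(\gamma)\,|a^\pm-a(\gamma^\pm)|^2\le T^{-O(1)}e^{-\delta/T}\,\mathcal D(f).$$
Therefore $\mathcal D(f)\ge(1-3\varepsilon)\mathcal Q(a)$ for small $T$. The min–max principle gives $\liminf\lambda_k^{m,A}/\ell_k\ge1$.

**Upper bound.** Let $\sigma_1<\dots<\sigma_p$ be the energies of the edges, and let $\mathcal Q_i$ be the part of $\mathcal Q$ at level $\sigma_i$. Let $V_i$ be the space of functions on $\mathcal G_0$ that are constant along all edges of energy less than $\sigma_i$, and let $V_{p+1}$ be the constants. Write $a=a_1+\dots+a_{p+1}$, with $a_i\in V_i\ominus V_{i+1}$ for the Euclidean norm $|\cdot|$ and $a_{p+1}$ constant. Then $\mathcal Q_i(a_i)\asymp e^{-\sigma_i/T}|a_i|^2$, and $\mathcal Q_i(a_j)=0$ for $j>i$. It follows that, uniformly in $a$,
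$$\mathcal Q(a)=(1+o(1))\sum_{i\le p}\mathcal Q_i(a_i).$$

Fix $i\le p$ and small $r,\delta>0$. From $\{E_m\le\sigma_i+\delta\}$, remove the slabs $\{|z_1|<r\}$ in the charts of the edges of level $\sigma_i$. Handles of index at least $2$ do not join components. So two minimizers are connected in what remains only if they are joined by edges of lower energy. Hence $a_i$ extends to a locally constant function on this set.

In each slab, interpolate by a function of $z_1$ whose derivative is proportional to $e^{-|\zeta_1|z_1^2/2T}$. Then extend, linearly in $a_i$, to a function $\phi_i$ with compact support in $\mathcal N$ and Lipschitz constant $O(T^{-1/2})|a_i|$, equal to $a_i(\gamma)$ near every $\gamma\in\mathcal G_0$. By (A.1), the slabs contribute at most $(1+2\varepsilon)\mathcal Q_i(a_i)$ to $\mathcal D(\phi_i)$. The rest of the gradient is supported in $\{E_m\ge\sigma_i+\delta\}$ and contributes $o(\mathcal Q_i(a_i))$.

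Put $\phi=\sum_{i\le p}\phi_i+a_{p+1}\chi(E_m)$, with $\chi$ as in the proof of Theorem 4.7. The slabs are disjoint, so for small $T$,
$$\mathcal D(\phi)\le(1+3\varepsilon)\mathcal Q(a)+e^{-(A-2)/T}|a|^2,\qquad\int\phi^2d\nu_T\ge(1-\varepsilon)\|a\|^2_{\mathsf w}.$$
Since $|a|^2=O(e^{E_*/T})\|a\|_{\mathsf w}^2$ and $A>2E_*+2$, the error term is $o(\ell_1)\|a\|^2_{\mathsf w}$. The min–max principle gives $\limsup\lambda_k^{m,A}/\ell_k\le1$. ∎
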